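\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\ov}{\overline}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[The Localization Problem for Uniform Algebras]{The Localization Problem\\ for Uniform Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a compact polynomially convex set $X\subset\C^2$ with $P(X)\neq C(X)$ such that $P(E)=C(E)$ for every proper closed subset $E$ of $X$. Thus a uniform algebra can be nontrivial even though it locally approximates every continuous function on its maximal ideal space. This answers in the negative a question from the 1965 Tulane symposium. The set $X$ lies in a smooth real hypersurface, and it yields counterexamples with smooth generators on every compact smooth manifold of dimension at least three. Anderson and Izzo proved that the answer is affirmative for real-analytic generators on real-analytic varieties. We show that their theorem extends to a Denjoy--Carleman class if and only if the class is quasianalytic.
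\end{abstract}

\maketitle

\section{Introduction}\label{intro}

For a compact Hausdorff space $X$, let $C(X)$ be the algebra of continuous complex-valued functions on $X$ with the supremum norm. A \emph{uniform algebra} on $X$ is a closed, point-separating subalgebra $A$ of $C(X)$ that contains the constants. Its maximal ideal space is denoted by $\mathfrak M_A$, and the equation $\mathfrak M_A=X$ means that $A$ has no characters other than the point evaluations. For compact $X\subset\C^n$, the closure of the polynomials in $C(X)$ is denoted by $P(X)$; its maximal ideal space is the polynomial hull $\widehat X$.

It follows from a theorem of Rainwater \cite{rainwater} that $A=C(X)$ as soon as every continuous function agrees near each point with some member of $A$. The problem list of the 1965 Tulane symposium \cite[p.~348]{birtel} asks whether local approximation is enough:
\begin{quote}
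\emph{Suppose that $\mathfrak M_A=X$, and that for every $f\in C(X)$ each point of $X$ has a neighborhood on which $f$ is a uniform limit of functions in $A$. Must $A=C(X)$?}
\end{quote}
Affirmative answers have been obtained in special cases, under the following weaker hypothesis introduced by Izzo \cite{izzo_localization}.

\begin{definition}
A uniform algebra $A$ on $X$ has the \emph{countable approximation property} if, given $f\in C(X)$, one can cover $X$ by countably many compact sets on each of which $f$ is a uniform limit of functions in $A$.
\end{definition}

Izzo \cite[Theorem~4.1]{izzo_localization} showed that this property implies $A=C(X)$ when $X=\mathfrak M_A$ is a compact two-manifold and $A$ is generated by $C^1$ functions. In higher dimensions there is the following theorem of Anderson and Izzo.

\begin{theorem}[\cite{anderson_izzo}, Theorem~1.3]\label{AI}
Let $K$ be a compact subset of a real-analytic subvariety $V$ of an open set in $\R^n$, and suppose that the boundary of $K$ relative to $V$ is a real-analytic subvariety of $V$. If $A$ is a uniform algebra on $K$ generated by functions real-analytic near $K$, if $\mathfrak M_A=K$, and if $A$ has the countable approximation property, then $A=C(K)$.
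\end{theorem}

Later Izzo \cite[Theorem~1.1]{izzo_discs} proved that, for the same sets and generators, the countable approximation property can be replaced by the weaker assumption that $K$ contains no \emph{analytic disc}. By this we mean a continuous injection $\sigma$ of the open unit disc $\D$ into $K$ such that $f\circ\sigma$ is holomorphic for all $f\in A$. As far as we know, the general question has remained open. Our main result answers it in the negative.

We will also determine how far real-analyticity can be relaxed, and for this we recall some terminology. Let $(\mu_k)_{k\ge0}$ be a sequence with $\mu_0=1$ such that $\mu_k/k!$ is nondecreasing and logarithmically convex, and $\mu_{k+1}\le C^{k+1}\mu_k$ for some $C$. The associated \emph{Denjoy--Carleman class} $\cQ$ consists of the smooth functions $f$ that locally satisfy estimates $|\partial^\alpha f|\le c^{|\alpha|+1}\mu_{|\alpha|}$, with $c$ independent of $\alpha$. The class contains the real-analytic functions, is closed under products, differentiation and composition, and satisfies the inverse function theorem; see \cite{bierstone_milman}. We may therefore speak of $\cQ$-submanifolds, which are always embedded and without boundary but need not be closed. The class is \emph{quasianalytic} if each of its members that vanishes to infinite order at a point vanishes near that point. By the Denjoy--Carleman theorem this happens exactly when $\sum\mu_{k-1}/\mu_k=\infty$. The choice $\mu_k=k!$ gives the real-analytic functions, $\mu_k=\prod_{j=1}^k j\log(j+e)$ gives a larger quasianalytic class, and the Gevrey classes $\mu_k=(k!)^s$, $s>1$, are not quasianalytic.

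\begin{theorem}\label{main}
There is a compact polynomially convex set $X\subset\C^2$ such that
\begin{enumerate}
\item[(i)] $P(X)\ne C(X)$;
\item[(ii)] $P(E)=C(E)$ for every proper closed subset $E$ of $X$;
\item[(iii)] $P(X)$ is Dirichlet on $X$, that is, the real parts of polynomials are dense in the real continuous functions on $X$;
\item[(iv)] $X\subset\{(z,w):\im w=\varphi(z,\re w)\}$ for a real $C^\infty$ function $\varphi$ on $\C\times\R$.
\end{enumerate}
The function $\varphi$ can be taken in any prescribed Denjoy--Carleman class that is not quasianalytic.
\end{theorem}

Property (ii) says that $P(X)$ is \emph{pervasive} in the sense of Hoffman and Singer \cite{hoffman_singer}, and it is much more than the question requires. There is no counterexample of the form $P(X)$ with $X\subset\C$, by Lavrentiev's theorem. Since $P(X)$ has real-analytic generators, Theorem~\ref{main} shows that the hypothesis on the boundary of $K$ cannot simply be dropped from Theorem~\ref{AI}. Property (iv) allows us to move the example into three-manifolds.

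\begin{theorem}\label{manifolds}
Let $\cQ$ be either $C^\infty$ or a Denjoy--Carleman class that is not quasianalytic. Let $K\subset\R^n$ be a compact set containing a three-dimensional $\cQ$-submanifold of $\R^n$. Then there is a uniform algebra $A\ne C(K)$ on $K$, generated by finitely many functions of class $\cQ$ on $\R^n$, such that $\mathfrak M_A=K$ and $K$ is covered by the relative interiors of two closed subsets $E_1,E_2$ with $\ov{A|_{E_j}}=C(E_j)$.
\end{theorem}

For quasianalytic classes the situation is the opposite.

\begin{theorem}\label{quasianalytic}
Let $\cQ$ be a quasianalytic Denjoy--Carleman class, and let the compact set $K\subset\R^n$ be the union of countably many $\cQ$-submanifolds $M_j$ of $\R^n$. Let $A$ be a uniform algebra on $K$ generated by a family $\Phi\subset C(K)$ of functions whose restrictions to each $M_j$ are of class $\cQ$, and suppose that $\mathfrak M_A=K$. Then either $A=C(K)$ or $K$ contains an analytic disc. In particular, $A=C(K)$ if $A$ has the countable approximation property.
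\end{theorem}

Real-analytic varieties are countable unions of real-analytic submanifolds, so this contains both Theorem~\ref{AI} and the theorem of \cite{izzo_discs}. It also covers all compact subanalytic sets. Together, the last two theorems give the following.

\begin{corollary}
Let $K$ be a compact real-analytic submanifold of $\R^n$ of dimension at least three, and let $\cQ$ be a Denjoy--Carleman class. The following are equivalent:
\begin{enumerate}
\item[(a)] $C(K)$ is the only uniform algebra on $K$ that is generated by functions of class $\cQ$, has maximal ideal space $K$, and has the countable approximation property;
\item[(b)] $\cQ$ is quasianalytic.
\end{enumerate}
\end{corollary}

By Izzo's theorem on two-manifolds, the dimension three cannot be lowered.

A uniform algebra is \emph{approximately local} if it contains every function on its maximal ideal space that it locally approximates. Anderson and Izzo \cite[Section~1]{anderson_izzo} asked whether this must hold when every point of $\mathfrak M_A$ is a peak point, and whether it must hold when $A$ has the countable approximation property on $\mathfrak M_A$. For a Dirichlet algebra on a metrizable space every point of the space is a peak point, so Theorem~\ref{main} answers both questions negatively.

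The construction draws on several earlier ideas. Building a nontrivial algebra by repeated extensions goes back to Cole \cite{cole}. Izzo \cite{izzo_dirichlet} used large compact pieces of the Riemann surfaces of logarithms to produce the first polynomially convex set in $\C^2$ satisfying (i) and (iii), and we use such pieces too. His algebra is regular, hence approximately local by a theorem of Wilken (see \cite[Section~1]{anderson_izzo}), so it cannot serve as a counterexample here. Property (ii) comes from an observation of Myrberg \cite{myrberg}: bounded holomorphic functions cannot distinguish the sheets of a covering that has too many branch points.

Section~\ref{prelims} contains the lemmas on Riemann surfaces, the essential one being Lemma~\ref{key}. Theorems~\ref{main} and~\ref{manifolds} are proved in Section~\ref{construction}. Theorem~\ref{quasianalytic} is proved in Section~\ref{positive}, which can be read independently.

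\section{Preliminaries}\label{prelims}

We need two classical approximation theorems. The first is the Runge theorem of Behnke--Stein and Royden, and the second is Bishop's localization theorem. For both, see \cite[Section~2]{FFW}.

\begin{theorem}\label{classical}
Let $L$ be a compact subset of a connected Riemann surface $R$, open or compact.
\begin{enumerate}
\item[(a)] Every function holomorphic near $L$ is a uniform limit on $L$ of meromorphic functions on $R$ with no poles on $L$.
\item[(b)] Let $f\in C(L)$. Suppose each point of $L$ has a compact neighborhood $N$ such that $f$ is a uniform limit on $L\cap N$ of functions holomorphic near $L\cap N$. Then $f$ is a uniform limit on $L$ of functions holomorphic near $L$.
\end{enumerate}
\end{theorem}

Here is the idea of the construction. The set $X$ will be a limit of Riemann surfaces on each of which $\bar z$ stays far from the holomorphic functions. Given such a surface $S$, a continuous function $f$, and a small open set $V$, we want a new surface on which $f$ is nearly holomorphic away from $V$. Cover most of $S$ by small discs $U_1,\dots,U_m$, and join their intersections to $V$ by a thin connected network $T$. On each set $T\cup U_i$ separately, $f$ is close to a holomorphic function. Now take these sets as separate sheets and join them at a very large number of branch points, all lying over $V$. Away from $V$ the sheets remain disjoint, so $f$ can be approximated there. But a function that is bounded and holomorphic on the \emph{whole} new surface is almost the same on all sheets, so it is almost a holomorphic function on $S$ and cannot be close to $\bar z$. We will use infinite spirals in place of branch points, because a spiral can be embedded in a real hypersurface.

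\begin{definition}
A \emph{surface over $\D$} is a Riemann surface $S$, not necessarily connected, with a locally biholomorphic map $z\colon S\to\D$. A function $F\in\cO(S)$ is \emph{good} if $|F-\bar z|\le 1/2$ on $S$. The surface $S$ is \emph{thick} if it carries no good function.
\end{definition}

Good functions are bounded by $3/2$, so they form a normal family. Their convex combinations and locally uniform limits are good. A surface with a thick open subset is thick.

\begin{lemma}\label{thick}
The disc $\D$ is thick. If $S$ is thick and $P$ is a closed discrete subset of $S$, then $S\setminus P$ has a thick, connected, relatively compact open subset.
\end{lemma}

\begin{proof}
A good function $F$ on $\D$ would give $2\pi r^2=\bigl|\int_{|z|=r}(\bar z-F)\,dz\bigr|\le\pi r$ for all $r<1$, which is false. A good function on $S\setminus P$ would extend to a good function on $S$. Hence $S\setminus P$ is thick, and so is one of its components. Exhaust that component by an increasing sequence of connected, relatively compact open sets. If each carried a good function, Montel's theorem would give one on the component.
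\end{proof}

Let $S$ be a surface over $\D$, and let $b$ be a meromorphic function on $S$ whose zeros and poles form a discrete set $P$. Put
\[
S[b]=\{(x,\lambda)\in(S\setminus P)\times\C: e^\lambda=b(x)\},
\]
and let $\pi(x,\lambda)=x$ and $\tau(x,\lambda)=(x,\lambda+2\pi i)$. Then $\pi\colon S[b]\to S\setminus P$ is a covering whose fibers are the orbits of $\tau$. The function $z\circ\pi$, which we again call $z$, makes $S[b]$ a surface over $\D$.

\begin{lemma}\label{average}
Let $m\ge1$, and let $\Sigma\subset S[b]$ be open with $\tau^m(\Sigma)=\Sigma$. If $\Sigma$ carries a good function, then it carries one that is invariant under $\tau^m$. In particular, $S[b]$ is thick if $S$ is thick.
\end{lemma}

\begin{proof}
If $F$ is good, so is $F_n=n^{-1}\sum_{k=1}^nF\circ\tau^{mk}$, and $|F_n\circ\tau^m-F_n|\le3/n$. Take the limit of a subsequence. For the last assertion, a $\tau$-invariant good function on $S[b]$ descends to $S\setminus P$, contrary to Lemma~\ref{thick}.
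\end{proof}

\begin{lemma}\label{key}
Let $S$ be a connected thick surface over $\D$, let $V\subset S$ be open and nonempty, let $f\in C(S)$, and let $\eps>0$. Then there are a meromorphic function $b\not\equiv0$ on $S$, a thick open set $\Sigma\subset S[b]$, and $h\in\cO(\Sigma)$ such that
\[
|h-f\circ\pi|<\eps\quad\text{on }\Sigma\setminus\pi^{-1}(V).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the sheets.} By Lemma~\ref{thick} and compactness there are open sets $U_1,\dots,U_m\Subset S$ with thick union such that $z$ maps each $U_i$ biholomorphically onto a round disc and $|f-c_i|<\eps$ on $\ov U_i$ for some constant $c_i$. Each nonempty $U_i\cap U_j$ is connected, because the inverses of $z|_{U_i}$ and $z|_{U_j}$ agree on an open and closed subset of the convex set $z(U_i)\cap z(U_j)$. Let $\Gamma\subset S$ be a connected finite union of compact smooth arcs that meets $V$ and every nonempty $U_i\cap U_j$.

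Using a cutoff function, choose $f_i\in C(S)$ equal to $c_i$ near $\ov U_i$ with $|f_i-f|<\eps$ everywhere. Since $\Gamma$ has zero area, the Hartogs--Rosenthal theorem shows that $f_i$ satisfies the hypothesis of Theorem~\ref{classical}(b) on $\Gamma\cup\ov U_i$. Hence there is a function $h_i$, holomorphic near $\Gamma\cup\ov U_i$, with $|h_i-f|<\eps$ on this set. Choose a connected open neighborhood $T$ of $\Gamma$ so small that
\begin{equation}\label{sheets}
h_i\in\cO(T\cup U_i)\quad\text{and}\quad|h_i-f|<\eps\ \text{ on }T\cup U_i\qquad(1\le i\le m).
\end{equation}
Define $U_n$ and $h_n$ for all integers $n$ by reading the index modulo $m$. Let $\zeta$ be a holomorphic coordinate mapping an open set $\Delta\subset T\cap V$ onto $\{|\zeta|<2\}$, and let $D=\{|\zeta|\le1\}\subset\Delta$. All these objects now stay fixed.

\emph{Step 2: joining the sheets.} Let $N$ be a positive integer. Since the additive Cousin problem is solvable on the open Riemann surface $S$, we can write $\log(1-\zeta^{-N})=a_N-a_N'$ on $\Delta\setminus D$, with $a_N\in\cO(S\setminus D)$ and $a_N'\in\cO(\Delta)$. Define a meromorphic function on $S$ by
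\[
b_N=e^{a_N}\ \text{ on }S\setminus D,\qquad b_N=(1-\zeta^{-N})e^{a_N'}\ \text{ on }\Delta.
\]
Its zeros are simple and are the points where $\zeta^N=1$. Its only pole is at $\zeta=0$. The part of $S[b_N]$ over $S\setminus D$ is the disjoint union of the images of the sections
\[
\sigma_{N,n}(x)=(x,a_N(x)+2\pi in),\qquad n\in\mathbb Z.
\]
The set
\[
\Sigma_N=\pi^{-1}(T)\cup\bigcup_{n\in\mathbb Z}\sigma_{N,n}(U_n\setminus D)
\]
is open in $S[b_N]$ and invariant under $\tau^m$.

\emph{Step 3: some $\Sigma_N$ is thick.} Suppose not. By Lemma~\ref{average}, each $\Sigma_N$ carries a good function $F_N$ invariant under $\tau^m$. Let $\omega=e^{2\pi i/m}$. On the $\tau$-invariant set $\pi^{-1}(T)$ write
\[
F_N=\sum_{l=0}^{m-1}G_{N,l},\qquad G_{N,l}=\frac1m\sum_{k=0}^{m-1}\omega^{-kl}F_N\circ\tau^k .
\]
Then $|G_{N,l}|\le3/2$ and $G_{N,l}\circ\tau=\omega^lG_{N,l}$. After removing isolated singularities we obtain a good function $F_N^0$ on $T$ with $G_{N,0}=F_N^0\circ\pi$, and functions $H_{N,l}\in\cO(T)$, bounded by $(3/2)^m$, with $(G_{N,l})^m=H_{N,l}\circ\pi$.

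Let $1\le l\le m-1$. The function $G_{N,l}\,e^{-l\lambda/m}$ is $\tau$-invariant, so it descends to a function $\beta$, holomorphic on $T$ off the zeros and pole of $b_N$, with $|\beta|\le\frac32|b_N|^{-l/m}$. As $l/m<1$, the singularities of $\beta$ at the simple zeros of $b_N$ are removable. Therefore $H_{N,l}=\beta^mb_N^l$ vanishes wherever $\zeta^N=1$. Every subsequential limit of $H_{N,l}$ as $N\to\infty$ thus vanishes on $\partial D$, and hence on the connected set $T$. So $H_{N,l}\to0$ on $T$, and for each $i$,
\begin{equation}\label{merge}
|F_N\circ\sigma_{N,i}-F_N^0|\le\sum_{l=1}^{m-1}|H_{N,l}|^{1/m}\longrightarrow0\quad\text{on }T\setminus D.
\end{equation}

Pass to a subsequence along which $F_N^0$ converges to a good function $F^0$ on $T$, and $F_N\circ\sigma_{N,i}$ converges to a good function $F^i$ on $(T\cup U_i)\setminus D$ for $1\le i\le m$. By \eqref{merge}, $F^i=F^0$ on $T\setminus D$. Since $D\subset T$, the function $F^i$ extends to a good function on $T\cup U_i$ that equals $F^0$ on $T$. Each nonempty $U_i\cap U_j$ is connected and meets $T$, so $F^i=F^j$ on it. The $F^i$ therefore define a good function on $U_1\cup\dots\cup U_m$, a contradiction.

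\emph{Step 4: the function $h$.} Fix $N$ with $\Sigma_N$ thick, and a thick connected open set $\Sigma'\Subset\Sigma_N$. The set $\Sigma_N\setminus\pi^{-1}(D)$ is the disjoint union of the open sets $\sigma_{N,n}((T\cup U_n)\setminus D)$. Define $\tilde h$ to be $h_n\circ\pi$ on the $n$th of them. Then $\tilde h$ is holomorphic near the compact set $L=\ov{\Sigma'}\setminus\pi^{-1}(V)$, and $|\tilde h-f\circ\pi|<\eps$ by \eqref{sheets}. Theorem~\ref{classical}(a) gives a meromorphic function $h$ on the component of $\Sigma_N$ containing $\Sigma'$ with $|h-f\circ\pi|<\eps$ on $L$. Let $\Sigma$ be $\Sigma'$ with the poles of $h$ removed. It is thick by Lemma~\ref{thick}.
\end{proof}

The next lemma is needed only for part (iii) of Theorem~\ref{main}. The device of cutting small holes about the roots of unity is familiar from McKissick's Swiss cheese \cite{mckissick}.

\begin{lemma}\label{logplus}
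Let $S$ be a connected thick surface over $\D$, let $q\in\cO(S)$, and let $\eps>0$. Then there are a thick open set $W\subset S$, a zero-free $b\in\cO(W)$, and a positive integer $N$ such that $\bigl|N^{-1}\log|b|-\log^+|q|\bigr|<\eps$ on $W$.
\end{lemma}

\begin{proof}
We may assume that $q$ is not constant. On $W_N=\{|1-q^N|>1/N\}$ we have
\[
\frac1{2N}\max(1,|q|^N)\le|1-q^N|\le2\max(1,|q|^N).
\]
So $b=1-q^N$ satisfies the required estimate on $W_N$ for all large $N$, and it suffices to show that $W_N$ is thick for all large $N$. Suppose instead that $W_N$ carries a good function $F_N$ for infinitely many $N$.

Take a smooth $\theta\colon\C\to[0,1]$ with $\theta(t)=0$ for $|t|\le3/2$ and $\theta(t)=1$ for $|t|\ge2$, and put $\theta_N(\xi)=\theta(N(1-\xi^N))$. Then $\theta_N\to1$ off the unit circle. The gradient of $\theta_N$ is $O(N^2)$ and is supported in $N$ discs of radius $O(N^{-2})$, so its $L^1$ norm is $O(1/N)$. The functions $(\theta_N\circ q)F_N$, extended by zero, are smooth and uniformly bounded on $S$. Their $\bar\partial$-derivatives tend to zero in $L^1_{\rm loc}$ off the discrete set of critical points of $q$. By Weyl's lemma, a weak-$*$ cluster point $F$ of these functions is holomorphic off that set. Since $|(\theta_N\circ q)(F_N-\bar z)|\le1/2$ and $\theta_N\circ q\to1$ almost everywhere, $F$ is good. This contradicts Lemma~\ref{thick}.
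\end{proof}

Finally we need cutoff functions. Fix a Denjoy--Carleman class $\cQ$ with $\sum\mu_{k-1}/\mu_k<\infty$. Let $\cB(\R^n)\subset\cQ$ be the Banach space of real smooth functions $\varphi$ on $\R^n$ with
\[
\|\varphi\|_{\cB}=\sup_\alpha\,\sup_{\R^n}\,|\partial^\alpha\varphi|/\mu_{|\alpha|}<\infty.
\]

\begin{lemma}\label{cutoff}
Let $L$ be a compact subset of an open set $U\subset\R^n$. There is a nonnegative $\chi\in\cB(\R^n)$, compactly supported in $U$ and equal to $1$ near $L$, such that $\|\chi\psi_k\|_{\cB}\to0$ whenever the $\psi_k$ are real harmonic functions on $U$ tending to $0$ locally uniformly.
\end{lemma}

\begin{proof}
By \cite[Theorem~1.4.2]{hormander}, if $(d_j)$ is positive and nonincreasing and $\sum d_j<\operatorname{dist}(L,\R^n\setminus U)$, there is $\chi\in C_c^\infty(U)$, equal to $1$ near $L$, with $0\le\chi\le1$ and $|\partial^\alpha\chi|\le c^{|\alpha|}/(d_1\cdots d_{|\alpha|})$. Here $c$ depends only on $n$. Take $d_j=\min(\eta,2c\mu_{j-1}/\mu_j)$ with $\eta$ small. Only finitely many $d_j$ equal $\eta$, so $|\partial^\alpha\chi|\le C2^{-|\alpha|}\mu_{|\alpha|}$ for some $C$.

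The sequence $\mu_{j-1}/\mu_j$ is decreasing and summable, so $j\mu_{j-1}/\mu_j\to0$. Hence $R^jj!=O(2^{-j}\mu_j)$ for every $R$. The interior estimates for harmonic functions now give $|\partial^\alpha\psi_k|\le\eps_k2^{-|\alpha|}\mu_{|\alpha|}$ on the support of $\chi$, with $\eps_k\to0$. Leibniz's rule and the inequality $\mu_i\mu_j\le\mu_{i+j}$ yield $\|\chi\psi_k\|_{\cB}\le C\eps_k$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{manifolds}}\label{construction}

Write points of $\C^2$ as $(z,w)$ with $w=u+iv$, and let $\rho(z,w)=(z,u)\in\C\times\R=\R^3$. For a real function $\varphi$ on $\R^3$ let $H_\varphi=\{v=\varphi(z,u)\}$. Note that $\rho$ is injective on $H_\varphi$.

We begin by deducing Theorem~\ref{manifolds} from Theorem~\ref{main}, by a standard method of extending a uniform algebra to a larger space. If $\cQ=C^\infty$, apply Theorem~\ref{main} and Lemma~\ref{cutoff} below with a Gevrey class.

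Let $X$ and $\varphi$ be as in Theorem~\ref{main}. Straighten a piece of the given three-manifold by a chart of class $\cQ$, and dilate. This gives a compact set $Y\subset K$ and a map $(z,u)$ of class $\cQ$, from a neighborhood of $Y$ in $\R^n$ to $\C\times\R$, that takes $Y$ homeomorphically onto $\rho(X)$. Multiplying $z$ and $u+i\varphi(z,u)$ by a cutoff function, we get functions $f_1,f_2$ of class $\cQ$ on $\R^n$ such that $(f_1,f_2)$ maps $Y$ homeomorphically onto $X$. Let $B$ be the algebra on $Y$ that corresponds to $P(X)$. A series of small positive multiples of cutoff functions gives $\theta\in\cB(\R^n)$ whose zero set is exactly $Y$.

Let $A$ be generated on $K$ by $f_1,f_2,\theta,\theta x_1,\dots,\theta x_n$. By the Stone--Weierstrass theorem, $A$ contains the ideal $I$ of all continuous functions vanishing on $Y$. Hence
\[
A=\{f\in C(K):f|_Y\in B\}\ne C(K).
\]
A character of $A$ either factors through $A/I=B$, and is then evaluation at a point of $Y$, or restricts to a character of $I$, and is then evaluation at a point of $K\setminus Y$. So $\mathfrak M_A=K$. If a closed set $E\subset K$ does not contain $Y$, then a measure on $E$ that annihilates $A$ is carried by $E\cap Y$, and so vanishes by Theorem~\ref{main}(ii). Thus $\ov{A|_E}=C(E)$. For $E_1$ and $E_2$ take the complements of open neighborhoods, with disjoint closures, of two points of $Y$. This proves Theorem~\ref{manifolds}.

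\medskip
For the proof of Theorem~\ref{main}, fix a class $\cQ$ that is not quasianalytic, and let $\cB=\cB(\R^3)$. We must realize the surfaces of Section~\ref{prelims} inside hypersurfaces of $\C^2$, and turn the holomorphic functions on them into polynomials.

\begin{definition}
A pair $(S,\varphi)$ is \emph{admissible} if
\begin{enumerate}
\item $S$ is a bounded, connected, locally closed, one-dimensional complex submanifold of $\D\times\C$, and the coordinate $z$ makes it a thick surface over $\D$;
\item $\varphi\in\cB$, $S\subset H_\varphi$, and $\partial\varphi/\partial u=0$ on a neighborhood of $\rho(S)$.
\end{enumerate}
An \emph{$\eps$-modification} of $(S,\varphi)$ is an admissible pair $(S',\varphi')$ with $\|\varphi'-\varphi\|_{\cB}<\eps$, together with a holomorphic map $\kappa\colon S'\to S$ such that $|\kappa(y)-y|<\eps$ for all $y\in S'$.
\end{definition}

An $\eps'$-modification of an $\eps$-modification is an $(\eps+\eps')$-modification. In an admissible pair or a modification, we may always replace the curve by a thick, connected, relatively compact open subset, by Lemma~\ref{thick}.

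\begin{lemma}\label{embed}
Let $(S,\varphi)$ be admissible, let $\Sigma$ be a thick surface over $\D$, and let $\pi\colon\Sigma\to S$ be holomorphic with $z\circ\pi=z$. Suppose that $g_k\in\cO(\Sigma)$ tend to $0$ locally uniformly, and that
\begin{equation}\label{real}
g_k(y)-g_k(y')\in\R\setminus\{0\}\quad\text{whenever }\pi(y)=\pi(y')\text{ and }y\ne y'.
\end{equation}
Then for each $\eps>0$ there are an index $k$, an open set $\Sigma_0\subset\Sigma$, and an $\eps$-modification $(S',\varphi')$ such that $\iota=(z,\,w\circ\pi+g_k)$ maps $\Sigma_0$ biholomorphically onto $S'$ and $\kappa=\pi\circ\iota^{-1}$.
\end{lemma}

Condition \eqref{real} is vacuous if $\pi$ is an inclusion. It holds for $g_k=i\lambda/k$ if $\Sigma$ is an open subset of $W[b]$ for an open set $W\subset S$.

\begin{proof}
Choose a thick connected open set $\Sigma_0\Subset\Sigma$, and an open set $S_0$ with $\pi(\ov\Sigma_0)\subset S_0\Subset\pi(\Sigma)$. The map
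\[
\Psi\colon S\times\R\to\C\times\R,\qquad\Psi(x,s)=(z(x),u(x)+s),
\]
is a local diffeomorphism and is injective on $S\times\{0\}$. So for small $r>0$ it maps $S_0\times(-r,r)$ diffeomorphically onto an open set $U$ on which $\partial\varphi/\partial u=0$. In particular $\varphi(\Psi(x,s))=v(x)$ for $(x,s)\in S_0\times(-r,r)$.

By \eqref{real}, $\im g_k$ is constant on the fibers of $\pi$. We may therefore define $\psi_k$ on $U$ by $\psi_k(\Psi(\pi(y),s))=\im g_k(y)$. Locally $\psi_k$ is a harmonic function of $z$ alone, and $\psi_k\to0$ locally uniformly. Let $\chi$ be given by Lemma~\ref{cutoff} for $U$ and $L=\Psi(\pi(\ov\Sigma_0)\times[-r/2,r/2])$. Take $k$ so large that $\|\chi\psi_k\|_{\cB}<\eps$ and $|g_k|<\min(\eps,r/2)$ on $\ov\Sigma_0$. Put $\varphi'=\varphi+\chi\psi_k$. Then $\partial\varphi'/\partial u=0$ near $L$, and for $y\in\ov\Sigma_0$,
\begin{gather*}
\rho(\iota(y))=\Psi(\pi(y),\re g_k(y))\in L,\\
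\varphi'(\rho(\iota(y)))=v(\pi(y))+\im g_k(y).
\end{gather*}
The first formula and \eqref{real} show that the immersion $\iota$ is injective on the compact set $\ov\Sigma_0$, so it embeds $\Sigma_0$. The second shows that $S'=\iota(\Sigma_0)$ lies in $H_{\varphi'}$. Since $\iota$ preserves $z$, the curve $S'$ is thick.
\end{proof}

\begin{lemma}\label{polynomial}
Let $(S,\varphi)$ be admissible, let $h_1,\dots,h_l\in\cO(S)$, and let $\eps>0$. Then there are an $\eps$-modification $(S',\varphi')$ and polynomials $p_1,\dots,p_l$ on $\C^2$ with $|p_i-h_i\circ\kappa|<\eps$ on $S'$.
\end{lemma}

\begin{proof}
Polynomials are uniformly continuous on bounded sets, so an approximation within $\eps/2$ remains one within $\eps$ after sufficiently small further modifications. It is therefore enough to treat a single function $h$.

We first make an arbitrarily small modification after which the curve lies in an algebraic curve. Choose connected open sets $S_1\Subset S_2\Subset S_3\Subset S$ with $S_1$ thick and $S_3$ smoothly bounded. The double of $S_3$ is a compact Riemann surface $R$ containing $S_3$. By Theorem~\ref{classical}(a) there are meromorphic functions $z_k,w_k$ on $R$ converging to $z,w$ uniformly on $\ov S_2$. Choose $r>0$ so that every $x\in S_1$ has a neighborhood $\Delta_x\subset S_2$ that $z$ maps biholomorphically onto the disc of radius $2r$ about $z(x)$. Once $|z_k-z|<r$ on $S_2$, Rouch\'e's theorem shows that $z_k-z(x)$ has exactly one zero $\nu_k(x)$ in $\Delta_x$, and that it is simple. The maps $\nu_k\colon S_1\to S_2$ are holomorphic and converge uniformly to the inclusion. Apply Lemma~\ref{embed} with $\Sigma=S_1$ and $g_k=w_k\circ\nu_k-w$. Here $\iota=(z_k,w_k)\circ\nu_k$. Any two meromorphic functions on $R$ are algebraically dependent, so the new curve lies in an algebraic curve.

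We may thus assume that some nonzero polynomial $Q$ vanishes on $S$; take one of least degree. Since $z$ is not constant on $S$, the polynomial $\partial Q/\partial w$ is not zero. By minimality it does not vanish identically on $S$, so its zeros on $S$ are discrete. Let $\Sigma$ be a thick, relatively compact open subset of their complement in $S$. For large $k$, the implicit function theorem gives $g_k\in\cO(\Sigma)$, tending uniformly to $0$, with
\[
Q(z,w+g_k)=h/k\quad\text{on }\Sigma.
\]
Apply Lemma~\ref{embed} again. On the resulting curve the polynomial $kQ$ equals $h\circ\kappa$.
\end{proof}

\begin{lemma}\label{step}
Let $(S,\varphi)$ be admissible and let $\eps>0$. Each of the following can be achieved by an $\eps$-modification $(S',\varphi')$. Closures are taken in $\C^2$.
\begin{enumerate}
\item[(a)] Given $f\in C(\C^2)$ and an open set $V\subset\C^2$ meeting $S$, there is a polynomial $p$ with $|p-f|<\eps$ on $\ov{S'}\setminus V$.
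\item[(b)] Given a polynomial $q$, there is a polynomial $p$ with $\bigl|\re p-\log^+|q|\bigr|<\eps$ on $\ov{S'}$.
\item[(c)] Given an open set $\Omega\subset\C^2$ containing $S$, the polynomial hull of $\ov{S'}$ lies in $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and (b) it suffices to obtain the estimates with $S'$ in place of $\ov{S'}$, since we can then shrink $S'$.

(a) Choose an open set $V_0\Subset V$ meeting $S$. Lemma~\ref{key}, applied with $V_0\cap S$ and $\eps/3$, gives $\Sigma$ and $h$. Let $0<\eta<\eps/3$. Apply Lemma~\ref{embed} with $g_k=i\lambda/k$, and then Lemma~\ref{polynomial} to $h\circ\iota^{-1}$. We obtain an $\eta$-modification $(S',\varphi')$, a holomorphic map $\gamma\colon S'\to\Sigma$, and a polynomial $p$ such that
\begin{equation}\label{lift}
\kappa=\pi\circ\gamma\quad\text{and}\quad|p-h\circ\gamma|<\eta\ \text{ on }S'.
\end{equation}
If $\eta$ is small enough, then for $y\in S'\setminus V$ we have $\kappa(y)\notin V_0$ and $|f(\kappa(y))-f(y)|<\eps/3$. Hence $|p(y)-f(y)|<\eps$.

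(b) Take $W$, $b$ and $N$ from Lemma~\ref{logplus}, applied with $\eps/3$. By Lemma~\ref{average}, $\Sigma=W[b]$ is thick. The function $h=\lambda/N$ on $\Sigma$ has real part $N^{-1}\log|b\circ\pi|$. Obtain \eqref{lift} as before, and use the uniform continuity of $\log^+|q|$ on bounded sets.

(c) Let $B$ be a closed ball containing the $\eps$-neighborhood of $S$, and let $S_0\Subset S$ be thick, connected and open. For $a=(a_1,a_2)\in B\setminus\Omega$, the functions $z-a_1$ and $w-a_2$ have no common zero on the open Riemann surface $S$. So $(z-a_1)h_1+(w-a_2)h_2=1$ for some $h_1,h_2\in\cO(S)$. These are bounded on $S_0$, and $B\setminus\Omega$ is compact. Hence there is a finite list of pairs $(h_1,h_2)$ such that, for every $a\in B\setminus\Omega$, some pair in the list satisfies
\[
|1-(z-a_1)h_1-(w-a_2)h_2|<1/4\quad\text{on }S_0.
\]
Apply Lemma~\ref{polynomial} to $(S_0,\varphi)$ and all the functions in the list, with a sufficiently small error. For every $a\in B\setminus\Omega$ we get a polynomial $1-(z-a_1)p_1-(w-a_2)p_2$ that has modulus at most $1/2$ on $S'$ and equals $1$ at $a$. The hull of $\ov{S'}$ lies in $B$, and therefore in $\Omega$.
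\end{proof}

We can now construct $X$. Consider two kinds of \emph{tasks}: pairs $(V,f)$, where $V$ belongs to a fixed countable base of open sets of $\C^2$ and $f\in\{\bar z,\bar w\}$, and polynomials $q$ with coefficients in $\mathbb Q+i\mathbb Q$. Arrange the tasks in a sequence in which each occurs infinitely often. We define admissible pairs $(S_n,\varphi_n)$ and compact neighborhoods $K_n$ of $\ov S_n$ by induction. To start, let $S_1=\D\times\{0\}$, let $\varphi_1=0$, and let $K_1$ be the closed ball of radius $2$ about the origin.

Given the $n$th stage, choose $0<\eps<2^{-n}$ so that the closed $\eps$-neighborhood of $\ov S_n$ lies in the interior of $K_n$. Apply Lemma~\ref{step}(a) or (b) to the $n$th task. This gives an $\eps$-modification $(S',\varphi')$, a polynomial $p_n$, and an open set $\Omega_n$ with $\ov{S'}\subset\Omega_n\subset K_n$, such that
\begin{align}
|p_n-f|&<2^{-n}\quad\text{on }\Omega_n\setminus V&&\text{if the task is }(V,f),\label{taskA}\\
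\bigl|\re p_n-\log^+|q|\bigr|&<2^{-n}\quad\text{on }\Omega_n&&\text{if the task is }q.\label{taskB}
\end{align}
There is one exception: if the task is $(V,f)$ and $V\cap S_n=\emptyset$, we skip it, taking $(S',\varphi')=(S_n,\varphi_n)$ and $\Omega_n=\operatorname{int}K_n$.

Next, Lemma~\ref{step}(c) gives a $2^{-n}$-modification $(S_{n+1},\varphi_{n+1})$ of $(S',\varphi')$ for which the hull of $\ov S_{n+1}$ lies in $\Omega_n$. That hull has a compact polynomially convex neighborhood in $\Omega_n$. So we can choose a compact neighborhood $K_{n+1}$ of $\ov S_{n+1}$, contained in the $2^{-n}$-neighborhood of $S_{n+1}$, with
\[
\widehat K_{n+1}\subset\Omega_n\subset K_n.
\]
This completes the induction. The set
\[
X=\bigcap_nK_n=\bigcap_n\widehat K_n
\]
is nonempty, compact and polynomially convex, and it lies in every $\Omega_n$. Each of its points is the limit of a sequence of points $x_n\in S_n$. We check the four assertions of Theorem~\ref{main}.

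(i) If a polynomial $p$ satisfied $|p-\bar z|<1/2$ on $X$, it would do so on some $K_n$, and would be a good function on the thick surface $S_n$. Hence $\bar z\notin P(X)$.

(ii) Let $E$ be a proper closed subset of $X$. Choose a basic open set $V$ that meets $X$ and misses $E$. Then $V$ meets $S_n$ for all large $n$, so the tasks $(V,\bar z)$ and $(V,\bar w)$ are each carried out infinitely often. By \eqref{taskA}, $\bar z$ and $\bar w$ belong to $P(E)$. The Stone--Weierstrass theorem gives $P(E)=C(E)$.

(iii) Let $\nu$ be a real measure on $X$ that annihilates the real parts of polynomials. By \eqref{taskB} and continuity in the coefficients, $\nu$ annihilates $\log^+|q|$ for every polynomial $q$. Since
\[
|q|^2=4\int_0^\infty r\log^+|q/r|\,dr,
\]
it annihilates every $|q|^2$. By polarization it annihilates $p\bar q$ for all polynomials $p$ and $q$, and so $\nu=0$.

(iv) We have $\|\varphi_{n+1}-\varphi_n\|_{\cB}<2^{1-n}$, so $\varphi_n$ converges in $\cB$, and in particular uniformly, to a function $\varphi$ of class $\cQ$. As $S_n\subset H_{\varphi_n}$ for all $n$, we get $X\subset H_\varphi$. The proof of Theorem~\ref{main} is complete. \qed

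\section{Proof of Theorem \ref{quasianalytic}}\label{positive}

We rely on two results of Izzo.

\begin{theorem}[\cite{izzo_manifolds}, Theorem~1.3]\label{izzo_theorem}
Let $A$ be a uniform algebra on $X=\mathfrak M_A$, and let $E\subset X$ be a closed set whose complement is an $m$-dimensional manifold. Suppose that the members of $A$ that are $C^1$ on $X\setminus E$ separate the points of $X$, and that at each point of $X\setminus E$ some $m$ of them satisfy $df_1\wedge\dots\wedge df_m\ne0$. Then $A$ contains every continuous function on $X$ that vanishes on $E$.
\end{theorem}

\begin{lemma}[\cite{izzo_discs}, Lemma~2.4]\label{izzo_lemma}
Let $L$ be a compact subset of an $m$-dimensional $C^2$ manifold $M$, and let $A$ be a uniform algebra on $L$ generated by a family $\Phi$ of functions that are $C^2$ near $L$. Suppose that $L$ contains a nonempty open subset of $M$ on which $df_1\wedge\dots\wedge df_m=0$ for all $f_1,\dots,f_m\in\Phi$. Then $\mathfrak M_A$ contains an analytic disc.
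\end{lemma}

As in \cite{izzo_discs}, we work with the \emph{essential set} $Z$ of $A$, the closure of the union of the supports of all annihilating measures. A Baire category argument will replace the filtrations used in \cite{anderson_izzo} and \cite{izzo_discs}. Every continuous function vanishing on $Z$ belongs to $A$. It follows that $\ov{A|_X}$ has maximal ideal space $X$ for every closed set $X$ with $Z\subset X\subset K$, and then, by the Shilov idempotent theorem, that $Z$ has no isolated points \cite[Lemmas~2.7 and~2.8]{izzo_discs}.

Suppose that $K$ contains no analytic disc and that $A\ne C(K)$, so that $Z\ne\emptyset$. Consider pairs $(M,U)$, where $M$ is a $\cQ$-submanifold of some $M_j$, the set $U$ is open in $\R^n$, and
\[
\emptyset\ne Z\cap U\subset M.
\]
Manifolds are $\sigma$-compact. So by Baire's theorem, if countably many submanifolds cover a nonempty open subset of $Z$, then one of them contains a nonempty open subset of $Z$. In particular such pairs exist. Choose one for which $m=\dim M$ is least. Then $m\ge1$, because $Z$ has no isolated points. Shrinking $M$ and $U$, we may assume that $M$ is a connected coordinate patch.

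Apply Lemma~\ref{izzo_lemma} to $\ov{A|_L}$, where $L$ is a closed coordinate ball in $M$. The maximal ideal space of this algebra is contained in $\mathfrak M_A=K$, so it contains no analytic disc. Hence there are $f_1,\dots,f_m\in\Phi$ whose Jacobian determinant $J$ is not identically zero on $M$. By quasianalyticity, the real function $g=|J|^2$ vanishes to infinite order at no point of $M$. Its zero set is therefore covered by the countably many sets
\[
\{x\in M:\partial^\alpha g(x)=0,\ d(\partial^\alpha g)(x)\ne0\},
\]
each of which is empty or a $\cQ$-submanifold of dimension $m-1$. By Baire's theorem and the minimality of $m$, these sets do not cover $Z\cap U$. So there is a point $p\in Z\cap U$ with $J(p)\ne0$.

Choose an open ball $B\subset\R^n$ about $p$ so small that $\ov B\subset U$, the set $M\cap\ov B$ is compact, and $J$ has no zero on it. Put $X=Z\cup(M\cap\ov B)$ and $E=X\setminus B$. Then $X\setminus E=M\cap B$, and Theorem~\ref{izzo_theorem} applies to $\ov{A|_X}$. Every measure annihilating $A$ is supported in $X$, and hence in $E$. Thus $Z\subset E$, which is impossible since $p\in Z\cap B$. This proves the dichotomy.

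The last assertion follows as in \cite[Section~1]{izzo_discs}. Suppose that $A$ has the countable approximation property and that $\sigma\colon\D\to K$ is an analytic disc. Choose $f\in C(K)$ with $f(\sigma(\zeta))=\bar\zeta$ for $|\zeta|\le1/2$. By Baire's theorem, $f$ is a uniform limit of functions in $A$ on the image of some open disc in $\{|\zeta|<1/2\}$. Then $\bar\zeta$ is holomorphic on that disc, which is absurd. \qed

\end{document}
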